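# Unbounded negativity on blow-ups of the complex plane at eleven points

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime N ≡ 1 (mod 3) with N ≥ 157, we construct eleven distinct points of the complex projective plane whose blow-up contains a smooth irreducible curve of self-intersection −N−1. Thus the negativity of curves on a blow-up of the plane cannot be bounded in terms of the number of points. The same follows for blow-ups of every smooth complex projective surface. This answers a question of Pokora and Roé, and shows that the global Harbourne constant of every surface is −∞.

## 1. Introduction

We work over ℂ unless stated otherwise.

### 1.1. The problem and earlier results

The Bounded Negativity Conjecture asserts that on a smooth projective surface the self-intersections of reduced irreducible curves are bounded below [BHK]. Much of the work on it for blow-ups concerns the following uniform version.

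**Question** (Pokora–Roé [PR, Question 1.2]). Let S be a smooth projective surface with bounded negativity, and let n ≥ 1. Is there a number b(S,n) such that C² ≥ −b(S,n) for every irreducible curve C on every n-fold blow-up of S?

For S = ℙ² and n ≤ 9 the answer is yes, because the anticanonical class of the blow-up is effective. As recorded in [PR], the existence of b(ℙ²,n) was unknown for every n > 9, and there was no surface for which the answer was known for all n.

A quantitative form was introduced by Bauer, Di Rocco, Harbourne, Huizenga, Lundman, Pokora and Szemberg [BDH]. Let H(S;n) be the infimum of C²/n, where C runs over the strict transforms of reduced curves under blow-ups of S at n distinct points. The *global Harbourne constant* is H(S) = infₙ H(S;n). Its finiteness would imply bounded negativity for all these blow-ups. In [BDH] it is left open whether H(S) = −∞ can ever occur, and Problem 3.10 there asks whether H(ℙ²) ≥ −4.

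For a plane curve B of degree d, let m₁,…,m_r be the multiplicities of its singular points, including infinitely near ones, and put

$$H(B)=\frac{d^2-\sum m_i^2}{r}.$$

To my knowledge, the best previous results are these.

* Line arrangements satisfy H > −4, and Wiman's arrangement has H = −225/67 [BDH].
* Reduced curves with ordinary singularities can have H arbitrarily close to −25/7 [PR].
* Roulleau's configurations of cubics have H tending to −4 [Rou].
* Irreducible rational nodal curves have H tending to −2 from above [BDH].
* On a fixed surface, curves of bounded geometric genus have bounded negativity [Hao].
* In positive characteristic, bounded negativity fails on certain rational surfaces, by a construction tied to Frobenius [CD].

In particular, all known complex examples had negativity at most linear in the number of points. It was open whether an irreducible complex plane curve can have H ≤ −2, and whether a reduced one can have H ≤ −4. Dimca, Harbourne and Sticlaru state the negative answers as conjectures [DHS, §1].

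### 1.2. New results

**Theorem A.** Let N be a prime with N ≡ 1 (mod 3). There are a smooth projective rational surface Z_N of Picard number 12 and a smooth irreducible curve C_N ⊂ Z_N with

$$C_N^2=-N-1,\qquad g(C_N)=\frac{(N-1)(N-3)}{4}.$$

If N ≥ 157, then Z_N is the blow-up of ℙ² at eleven distinct points.

There are infinitely many such primes, and we obtain the following consequences.

**Corollary B.** For every n ≥ 11, the number b(ℙ²,n) does not exist, and H(ℙ²;n) = −∞. There are irreducible plane curves B with at most eleven singular points and H(B) arbitrarily negative.

**Corollary C.** Let S be any smooth projective surface, and let δ be the degree of a finite morphism S → ℙ². For every n ≥ 11δ, the blow-ups of S at n distinct points contain smooth irreducible curves of arbitrarily negative self-intersection. In particular, b(S,n) does not exist and H(S) = −∞.

So the question of Pokora and Roé has a negative answer for every surface. Problem 3.10 of [BDH] also has a negative answer, and the two conjectures of [DHS] just mentioned are false. In §6 we also answer a question of Cheng and van Dobben de Bruyn on families of surfaces.

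The surface Z_N varies with N. Theorem A therefore does not decide the Bounded Negativity Conjecture for an individual surface. It shows that bounded negativity cannot hold uniformly in a smooth projective family. For the plane, the existence of b(ℙ²,n) remains undecided only for n = 10.

### 1.3. The idea

Our construction loosely resembles an idea of Autissier, Chambert-Loir and Gasbarri [ACG]. They move a curve in a Shimura variety by Hecke correspondences. These are étale, so the numerical invariants of the curve are multiplied by the degree while the ambient variety stays the same. Any additive constant in a proposed inequality is thereby overwhelmed. Hecke translates of Shimura curves do not themselves give unbounded negativity [BHK, MT].

We instead apply an isogeny of degree N fibrewise to E × ℙ¹, where E is the elliptic curve with j-invariant 0. The isogeny is twisted so that the resulting cover is étale over the orbifold in which three fibres have order N. The covering surface has c₁² = c₂ = 0 for every N.

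We pull back a curve of self-intersection 3N−3 that has contact of order N with each of the three fibres. Downstairs, resolving these contacts takes 3N blow-ups and leaves self-intersection −3. Upstairs, it takes only three blow-ups and leaves self-intersection −3N.

Finally, complex multiplication makes the construction equivariant for a group of order three. The quotient is birational to a Halphen surface of index N, and Halphen surfaces of every index are blow-ups of the plane at nine points.

Ramified covers were used earlier in the study of Harbourne constants in [Rou] and [PR]. The new feature here is that the number of points does not grow with the degree of the cover.

**Notation.** Throughout, ω = exp(2πi/3), and N = 2k+1 is a prime congruent to 1 modulo 3. Thus k ≥ 3.

## 2. An equivariant function on the Fermat cubic

Let E ⊂ ℙ² be the smooth cubic v³ = u³ − w³, and let

$$\sigma(u:v:w)=(u:\omega v:w).$$

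The quotient by σ is the map (u:w): E → ℙ¹. It is ramified exactly at the three fixed points O₁, O₂, O₃ of σ, which are the points with v = 0. At each O_j the function v/w is a local parameter.

**Lemma 1.** There are a rational function f of degree 3k on E and a point P ∈ E such that:

1. f∘σ = ωf;
2. f(O_j) = 0 for j = 1, 2, 3;
3. f(P) = 1, the ramification index of f is N at each of P, σP, σ²P, and f is unramified elsewhere.

*Proof.* Let V ⊂ H⁰(E, O_E(k)) be the space of sections

$$G_0(u,w)-v\,G_1(u,w),$$

where G₀ and G₁ are forms of degrees k and k−1. The vanishing orders of its nonzero elements at O_j are

$$0,3,\dots,3k\qquad\text{and}\qquad 1,4,\dots,3k-2.$$

Hence dim V = 2k+1 = N. These orders add up to 3k²+k, so the ramification weight of V at O_j is

$$(3k^2+k)-\binom N2=k^2.$$

By the Plücker formula [ACGH, Chapter I, Exercises C], a linear series of degree d and projective dimension r on a curve of genus g has total ramification weight (r+1)(d+r(g−1)). For V this equals 3kN, which exceeds 3k². So V has a ramification point P ∉ {O₁,O₂,O₃}. That is, some nonzero s ∈ V vanishes at P to order at least N.

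Write s = s₀ − s₁ with s₀ = G₀ and s₁ = vG₁. The map (u:w) is unramified at P, and v(P) ≠ 0. Hence each of s₀ and s₁, if nonzero, vanishes at P to order at most k < N. It follows that both are nonzero and have the same order m ≤ k at P.

Put f = s₁/s₀. This function satisfies (1), and so it is nonconstant. Let Δ be the greatest common divisor of the zero divisors of s₀ and s₁, and let c = deg Δ. Then deg f = 3k − c. The divisor Δ is σ-invariant and contains mP, so c ≥ 3m.

The function 1 − f = s/s₀ vanishes at P to some order ν ≥ N − m > 0. By (1), f has ramification index ν at each of the three distinct points P, σP, σ²P. The Riemann–Hurwitz formula gives

$$6k-2c\ \ge\ 3(\nu-1)\ \ge\ 6k-3m\ \ge\ 6k-c.$$

Therefore c = m = 0 and ν = N, and there is no other ramification. Finally, s₁ vanishes at O_j and Δ = 0, so f(O_j) = 0. ∎

Let Y = E × ℙ¹, with coordinate x on ℙ¹, and let σ act on Y by

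$$\sigma(Q,x)=(\sigma Q,\omega x).$$

Put B_i = E × {ωⁱ} for i = 0, 1, 2.

The graph Γ ⊂ Y of f is smooth and σ-invariant. Its normal bundle is the pull-back under f of the tangent bundle of ℙ¹, so

$$\Gamma^2=2\deg f=3N-3. \tag{1}$$

By Lemma 1, Γ meets B_i with contact of order N at (σⁱP, ωⁱ), and transversally at 3k − N = k − 1 further points.

## 3. The twisted isogeny and the negative curve

### 3.1. The cover

Let U = Y ∖ (B₀ ∪ B₁ ∪ B₂). Then

$$H_1(U,\mathbb Z)=H_1(E,\mathbb Z)\oplus H_1(\mathbb P^1\smallsetminus\{1,\omega,\omega^2\},\mathbb Z).$$

The second summand is generated by small loops γ₀, γ₁, γ₂ around the three punctures. Their sum is zero, and σ permutes them cyclically. Each summand has rank two, and σ acts on it with σ² + σ + 1 = 0. So each summand is a free ℤ[ω]-module of rank one, with ω acting as σ, and γ₀ generates the second.

Since N ≡ 1 (mod 3), there is λ ∈ 𝔽_N with λ² + λ + 1 = 0. Note that λ ≠ 0, 1. Regard 𝔽_N as a ℤ[ω]-module through ω ↦ λ. Sending γ₀ and a generator of the first summand to 1 defines a homomorphism φ: H₁(U,ℤ) → 𝔽_N with

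$$\varphi\circ\sigma_*=\lambda\varphi,\qquad \varphi(H_1(E,\mathbb Z))=\mathbb F_N,\qquad \varphi(\gamma_i)=\lambda^i\neq0. \tag{2}$$

By the Riemann existence theorem, φ defines a connected cyclic étale cover of U of degree N. Let π: W → Y be the normalization of Y in this cover.

Since φ(γ_i) generates 𝔽_N, the cover is totally ramified along B_i. Over a neighbourhood of any point of B_i it has the analytic form

$$(z,\tau)\longmapsto (z,\ x=\omega^i+\tau^N), \tag{3}$$

where z is any local coordinate on E. Hence W is a smooth projective surface.

The fibre of x∘π: W → ℙ¹ over ωⁱ is N·D_i, where D_i ≅ E. Every other fibre is an étale cover of E, which is connected by (2). So it is a smooth curve of genus one.

**Lemma 2.** The automorphism σ lifts to an automorphism of W of order three, again denoted by σ. It has exactly six fixed points: one point a_j over each (O_j, 0), and one point b_j over each (O_j, ∞). Its eigenvalues on the tangent space are (ω, ω) at a_j and (ω, ω²) at b_j.

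*Proof.* By (2), σ preserves the kernel of φ. It therefore lifts to the cover of U, and hence to W. The lifts of the powers of σ form a group of order 3N. A subgroup of order three maps isomorphically onto ⟨σ⟩, which gives a lift of order three.

Let t_a denote the deck transformation corresponding to a ∈ 𝔽_N. By (2), σt_aσ⁻¹ = t_{λa}.

The fixed points of σ on Y are the six points (O_j, 0) and (O_j, ∞), and all lie in U. The fibre of π over each of them is an 𝔽_N-torsor. On this torsor σ acts as an affine map with linear part λ ≠ 1, so it has exactly one fixed point.

Since π is étale at these points, the eigenvalues can be read off on Y. There we use the coordinates (v/w, x) at (O_j, 0) and (v/w, 1/x) at (O_j, ∞). ∎

### 3.2. The pull-back of the graph

Let Γ_W be the pull-back of the divisor Γ under π. Let p_i ∈ D_i be the unique point over (σⁱP, ωⁱ). The points p₀, p₁, p₂ form a free σ-orbit.

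**Lemma 3.** The curve Γ_W is reduced, irreducible and σ-invariant. It has an ordinary N-fold point at each p_i and is smooth elsewhere. It contains the points a_j and avoids the points b_j.

*Proof.* Over U the curve is smooth, because π is étale there.

At σⁱP, choose a local coordinate z on E with f − ωⁱ = z^N. By (3), Γ_W has the local equation τ^N = z^N at p_i. This is an ordinary N-fold point.

At any other point of Γ ∩ B_i we may take z = f − ωⁱ. There is exactly one point of W over it, and there Γ_W has the smooth local equation τ^N = z. Such points exist because k − 1 > 0.

Every irreducible component of Γ_W surjects onto Γ, so all components pass through such a point. Since Γ_W is smooth there, it is irreducible. Invariance is clear, and the last assertion follows from f(O_j) = 0. ∎

Let W′ be the blow-up of W at the six points p₀, p₁, p₂, a₁, a₂, a₃, and let Γ′ be the strict transform of Γ_W. It is smooth and irreducible, and by (1)

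$$\Gamma'^{\,2}=N(3N-3)-3N^2-3=-3N-3. \tag{4}$$

### 3.3. The quotient

The action of σ lifts to W′. By Lemma 2, its fixed locus consists of the three exceptional curves over the a_j and the three points b_j. Hence W′/⟨σ⟩ is smooth except for three singular points of type A₂, the images of the b_j.

**Definition.** Let Z = Z_N be the minimal resolution of W′/⟨σ⟩. The image of Γ′ avoids the singular points, so it defines a curve C = C_N on Z.

Taking invariants under a finite group is exact in characteristic zero. Hence C ≅ Γ′/⟨σ⟩, and C is smooth and irreducible.

The quotient map has degree three and is étale at the generic point of the invariant curve Γ′. So Γ′ is the pull-back of C as a divisor, and (4) gives

$$C^2=\tfrac13\,\Gamma'^{\,2}=-N-1.$$

The map Γ′ → Γ ≅ E has degree N. It is totally ramified over the 3(k−1) transversal intersection points and unramified elsewhere. Thus

$$2g(\Gamma')-2=3(k-1)(N-1)=6k(k-1).$$

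The map Γ′ → C has degree three and exactly three ramification points, one over each a_j. So 6k(k−1) = 3(2g(C) − 2) + 6, and

$$g(C)=k(k-1)=\frac{(N-1)(N-3)}4.$$

It remains to identify Z.

## 4. The surface is a two-point blow-up of a Halphen surface

**Proposition 4.** The surface Z is the blow-up at two distinct points p, q of a smooth rational surface X with K_X² = 0. The surface X has a relatively minimal elliptic fibration over ℙ¹ whose singular fibres are:

* one fibre of type IV;
* one fibre of type IV\*;
* one multiple fibre N·D, with D smooth.

Moreover K_X ∼ −D.

*Proof.* Let X′ be obtained from W in the same way as Z, but without blowing up the points p_i. These points form a free orbit, so Z is the blow-up of X′ at a single point p.

The invariant function x³ defines a morphism X′ → ℙ¹. Its fibres over points other than 0, 1, ∞ are smooth curves of genus one. Its fibre over 1 is N·D, where D ≅ E is the common image of the D_i. The point p lies on D.

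The fibres of W over 0 and ∞ are curves of genus one, on each of which σ acts with three fixed points. Their quotients give smooth rational curves R₀ and R_∞ on X′.

*The fibre over 0.* Near a_j use the coordinates z = v/w and x. In the chart (z, y = x/z) of the blow-up, σ acts by (z,y) ↦ (ωz,y). The quotient has coordinates (z³,y), and x³ = z³y³. Hence the fibre is

$$3R_0+A_1+A_2+A_3,$$

where the A_j are the images of the exceptional curves. They are disjoint smooth rational curves, and each meets R₀ transversally once. Intersecting the fibre with its components gives A_j² = −3 and R₀² = −1.

*The fibre over ∞.* Near b_j use the coordinates z = v/w and ξ = 1/x, on which σ acts by ω and ω². The resolution of this A₂ point is a chain of two (−2)-curves. The curve R_∞, given by ξ = 0, meets one end of the chain transversally. The function ξ³ vanishes to order 3 along R_∞, and to orders 2 and 1 along the successive curves of the chain. Intersecting the fibre with R_∞ gives 3R_∞² + 6 = 0, so R_∞² = −2. This is a fibre of type IV\*.

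Contract the (−1)-curve R₀ to a point q, and call the resulting surface X. The curves A_j become three (−2)-curves meeting pairwise transversally at q, which is a fibre of type IV. The fibration on X is now relatively minimal. The points p and q lie in different fibres, and Z is the blow-up of X at p and q.

The topological Euler number of X is 4 + 8 = 12. As for every relatively minimal elliptic surface, K_X² = 0. Noether's formula gives χ(O_X) = 1. Let F denote the class of a fibre. The canonical bundle formula [BHPV, V.12] gives

$$K_X\sim(\chi(\mathcal O_X)-2)F+(N-1)D\sim -ND+(N-1)D=-D.$$

So all plurigenera of X vanish. Since χ(O_X) = 1, also h¹(O_X) = 0. By Castelnuovo's criterion, X is rational. ∎

A rational surface with K² = 0 has Picard number 10. So Z has Picard number 12, which proves the first assertion of Theorem A.

*A numerical check.* Let E_p be the exceptional curve over p, and let D̃ be the strict transform of D on Z. Then K_Z = −D̃ + R₀. From the construction,

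$$C\cdot E_p=N,\qquad C\cdot\widetilde D=k-1,\qquad C\cdot A_j=1.$$

The curve C has degree 3kN over the base, so C·R₀ = kN − 1. Therefore K_Z·C = 2k², and

$$C^2+K_Z\cdot C=2k^2-2k-2=2g(C)-2,$$

as adjunction requires.

## 5. Eleven distinct points

Write K = K_X. Call a class e ∈ Pic X *exceptional* if e² = K·e = −1. An exceptional class satisfies e·D = 1 and e·F = N.

**Lemma 5.** Let e be an exceptional class that has nonnegative intersection with every component of the two reducible fibres. Then e is the class of a (−1)-curve.

*Proof.* The divisor D is nef and (K − e)·D = −1, so h²(e) = h⁰(K − e) = 0. By Riemann–Roch, e is effective.

Since e·D = 1, we can write e = M + V, where M is an irreducible curve with M·D = 1 and V is an effective divisor supported in fibres. Adjunction gives M² = 2p_a(M) − 1 ≥ −1. Now

$$-1=e^2=M^2+M\cdot V+e\cdot V,$$

and the last two terms are nonnegative. Hence M² = −1 and M·V = e·V = 0. In particular M is a (−1)-curve and V² = 0.

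By Zariski's lemma [BHPV, III.8.2], V is numerically a nonnegative rational multiple of F. Since M·V = 0 and M·F > 0, we get V = 0. ∎

**Proposition 6.** If N ≥ 157, then X contains nine pairwise disjoint (−1)-curves that avoid p and q.

*Proof.* **Step 1: a numerical criterion.** Remove one component of multiplicity one from each of the two reducible fibres. Call the remaining eight components Θ₁,…,Θ₈. They span a negative definite root lattice of type A₂ ⊕ E₆ in K^⊥. Their multiplicities add up to 2 in the fibre of type IV, and to 11 in the fibre of type IV\*.

Suppose that an exceptional class e satisfies

$$0\le e\cdot\Theta_i\le14\qquad(1\le i\le 8). \tag{5}$$

Since e·F = N ≥ 11·14, the class e is also nonnegative on the two removed components. By Lemma 5 it is the class of a (−1)-curve.

**Step 2: a suitable basis.** Call (ℓ; e₁,…,e₉) a *standard basis* of Pic X if it is an orthogonal basis with

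$$\ell^2=1,\qquad e_i^2=-1,\qquad K=-3\ell+\sum e_i.$$

The Picard lattice of every rational surface with K² = 0 has such a basis.

For α ∈ K^⊥ the number α² is even, and the Eichler transvection

$$T_\alpha(y)=y+(y\cdot K)\,\alpha-\Bigl(y\cdot\alpha+\tfrac12\alpha^2\,(y\cdot K)\Bigr)K$$

is an isometry of Pic X fixing K. So it takes standard bases to standard bases. For an exceptional class e,

$$T_\alpha(e)\cdot\Theta_i=e\cdot\Theta_i-\alpha\cdot\Theta_i.$$

The lattices A₂ and E₆ both have discriminant 3. Hence every vector of 3ℤ⁸ has the form (α·Θ_i)ᵢ for some α in the span of the Θ_i. After applying a suitable T_α, we obtain a standard basis with

$$e_1\cdot\Theta_i\in\{6,7,8\}\qquad(1\le i\le8).$$

Denote this particular class e₁ by e°.

Call two exceptional classes e, e′ *adjacent* if e·e′ = 0. Then e − e′ has square −2 and lies in K^⊥, which is negative semidefinite by the Hodge index theorem. The Cauchy–Schwarz inequality gives |(e − e′)·Θ_i| ≤ 2. By (5), we conclude:

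(∗) Every exceptional class joined to e° by a chain of at most three adjacencies is the class of a (−1)-curve.

In particular e₁,…,e₉ are the classes of nine disjoint (−1)-curves.

**Step 3: avoiding the two points.** For a standard basis, put ℓ_{ij} = ℓ − e_i − e_j for i ≠ j. These classes are exceptional. The class ℓ_{ij} is adjacent to e_m and to ℓ_{im} whenever m ∉ {i,j}.

Suppose that all the e_i and all the ℓ_{ij} are classes of (−1)-curves, and identify the classes with the curves. Suppose also that some e_i contains p or q.

The eight curves ℓ_{ij} with j ≠ i are pairwise disjoint, so at most two of them meet {p,q}. Choose j such that ℓ_{ij} avoids {p,q}. Among the seven indices m ∉ {i,j}, at most two have ℓ_{im} meeting {p,q}, and at most two have ℓ_{jm} meeting {p,q}. Choose m for which neither curve does.

Now perform the quadratic transformation

$$(\ell;\ e_i,e_j,e_m)\longmapsto(2\ell-e_i-e_j-e_m;\ \ell_{jm},\ell_{im},\ell_{ij}),$$

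keeping the other six classes. The result is a standard basis whose nine exceptional classes are disjoint (−1)-curves. The three new curves avoid p and q. So strictly fewer of the points p, q lie on the nine curves than before.

At most two such steps are needed. For the first step, the classes e_i and ℓ_{ij} are within two adjacencies of e°. For the second step, they are within three. By (∗), both steps can be carried out. ∎

*End of the proof of Theorem A.* Contract the nine curves of Proposition 6. The result is a smooth rational surface of Picard number one, hence ℙ². The images of the nine curves and of p and q are eleven distinct points. By Proposition 4, Z is the blow-up of ℙ² at these points. ∎

## 6. Consequences

In this section N ≥ 157.

*Proof of Corollary B.* The curve C_N has positive genus, so it is the strict transform of an irreducible plane curve B_N. Blowing up n − 11 further points outside C_N does not change its self-intersection. Letting N tend to infinity shows that b(ℙ²,n) does not exist and that H(ℙ²;n) = −∞.

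Since C_N is smooth, the singular points of B_N are among the eleven points, and there are no infinitely near singular points. Let d be the degree of B_N and let r ≤ 11 be the number of its singular points. At each of the other 11 − r points the multiplicity is at most one. Therefore

$$d^2-\sum_{\text{singular points}}m_i^2\ \le\ -N-1+(11-r)<0.$$

In particular r ≥ 1, and

$$H(B_N)\le-1-\frac{N-10}{r}\le-\frac{N+1}{11}.\qquad ∎$$

*Proof of Corollary C.* Let ψ: S → ℙ² be finite of degree δ. Compose ψ with a general element of PGL₃(ℂ). Then ψ is étale over the eleven points, so

$$\widetilde S=S\times_{\mathbb P^2}Z_N$$

is the blow-up of S at 11δ distinct points. The map S̃ → Z_N is finite of degree δ, and the pull-back of C_N is the curve

$$C'=S\times_{\mathbb P^2}C_N .$$

By Kleiman's theorem on the transversality of a general translate [Kl], C′ is smooth.

The Fulton–Hansen theorem [FH] states that if an irreducible complete variety maps to ℙʳ × ℙʳ with image of dimension greater than r, then the preimage of the diagonal is connected. Applied to the finite map S × C_N → ℙ² × ℙ², it shows that C′ is connected.

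Thus C′ is smooth and irreducible, with C′² = −δ(N+1). For n > 11δ, blow up further points outside C′. ∎

Finally, consider a smooth projective family of surfaces over an integral base of finite type over ℤ. Cheng and van Dobben de Bruyn [CD, §4] ask whether there is a finite set Σ ⊂ ℚ² with the following property. Every geometrically integral curve of negative self-intersection, in a fibre of characteristic p > 0, has self-intersection a·pᵉ + b for some (a,b) ∈ Σ and some integer e ≥ 1.

**Corollary D.** No such set exists for the family of blow-ups of ℙ² at eleven ordered distinct points, taken over the configuration scheme over ℤ.

*Proof.* We use the specialization argument of [CD, §4]. Fix N, and spread out the eleven points and C_N over a finitely generated subring of ℂ. For all but finitely many primes p, we obtain a smooth geometrically irreducible curve of self-intersection −N−1 on a blow-up of the plane at eleven distinct rational points over a finite field of characteristic p. This curve is the only effective divisor in its class. So it is defined over the residue field of the corresponding point of the configuration scheme.

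If Σ existed, a single pair (a,b) ∈ Σ would satisfy a·pᵉ + b = −N−1 for infinitely many p, with e ≥ 1 depending on p. This forces (a,b) = (0, −N−1). Since N takes infinitely many values, Σ cannot be finite. ∎
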